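\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[scale=0.8]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\WW}{\mathbf{W}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ind}[1]{{\bf 1}_{#1}}
\newcommand{\di}{\mathrm{d}}
\DeclareMathOperator{\artanh}{artanh}

\title{Ballistic annihilation with finitely many speeds:\\
the decay exponents are $0,\ \frac12,\ \frac23,\ \frac34,\ \dots$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bullets start from a Poisson point process on the line, move at i.i.d.\ speeds and annihilate in pairs when they meet. For every law on a finite set of $M$ speeds, we prove that the density of bullets at time $t$ is of order $t^{-1+1/d}$ for an integer $d\in\{1,\dots,M\}$, and that exactly $d$ speeds have a density of that order. For every set of speeds, all the values of $d$ occur, and the density of surviving bullets is a continuous function of the law. In particular, the critical exponent of the symmetric model with four speeds, estimated at $0.72$ by Krapivsky, Redner and Leyvraz in 1995, is equal to $3/4$.
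\end{abstract}

\section{Introduction}\label{sec:intro}
Place bullets on the line, give them independent random speeds, and remove two bullets whenever they collide. How many are left at time $t$? This model is called ballistic annihilation, or the colliding bullets problem when space and time are exchanged. It has no monotonicity and, from three speeds on, the fate of a bullet depends on the order in which the collisions occur.

\medskip
With two speeds, the model is coded by a random walk: the density tends to a positive limit, except for equal weights, where it decays like $t^{-1/2}$~\cite{EF85,BF95}. With the speeds $-1,0,1$ and symmetric weights, a third behaviour appears. If $q$ is the weight of the speed $0$, the density decays like $t^{-1/2}$ for $q<1/4$, decays like $t^{-2/3}$ for $q=1/4$, and has a positive limit for $q>1/4$. This was found in the physics literature~\cite{DRFP95,KRL95} and, after partial results in~\cite{ST17,DKJRSZ19}, it was proved by Haslegrave, Sidoravicius and Tournier~\cite{HST21}. Their proof is an exact solution, which relies on the symmetry of the model.

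Less is known outside these two solvable cases. Junge and Lyu~\cite{JL22} bound the survival region for three asymmetric speeds. Meisel~\cite{Meisel25} proves that, on a half-line and with finitely many speeds, infinitely many bullets survive. For four symmetric speeds, the simulations of Krapivsky, Redner and Leyvraz~\cite{KRL95} show a special initial condition at which all the densities decay with the same exponent, close to $0.72$. Variants with creations of bullets, which have non-empty stationary measures, are studied for two speeds by Casse~\cite{Casse24}. To our knowledge, no decay exponent had been determined rigorously for a model in which four or more speeds coexist.

\medskip
This article finds the order of the density for \emph{every} law with finite support. By Theorem~\ref{thm:decay}, the only possible exponents are the numbers $1-1/d$, where $d$ counts the speeds that coexist at large times. The exponents $0$, $1/2$ and $2/3$ are thus the first terms of a sequence which does not depend on the values of the speeds. By Theorem~\ref{thm:phases}, any subset of the speeds can be made to coexist by a suitable choice of the weights, and all the phase transitions are continuous. For four symmetric speeds, the critical exponent is $3/4$, see Corollary~\ref{cor:four}.

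\medskip
The proofs do not solve the model. They combine an identity, obtained by running the model on a ring, with an inequality, obtained by inserting parallel bullets into that ring. Several ingredients are classical. The independence of the two sides of a living bullet, and the probability that all the bullets between two trajectories annihilate, are at the basis of~\cite{Piasecki95,DRFP95}. Counting cyclic words through a marked letter goes back to fluctuation theory~\cite{Spitzer56}, and odd cycles already appear in the law of the number of survivors found by Broutin and Marckert~\cite{BM20} for atomless speeds. The insertion argument is an instance of the multi-valued map principle. The problem with continuous speeds is not treated here.

\paragraph{Content:}
Section~\ref{sec:def} defines the model and its dominant speeds. Section~\ref{sec:res} states Theorems~\ref{thm:decay} and~\ref{thm:phases} and applies them to two, three and four speeds. Section~\ref{sec:heu} explains informally where the exponents come from. The proofs are in Section~\ref{sec:proof}.

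\section{Definition of the model}\label{sec:def}
\subsection{Bullets and densities}
Fix $M\geq 2$ speeds $v_1<\dots<v_M$. After a linear change of time, we can assume that $v_M-v_1=1$. We set $\delta=\min_j(v_{j+1}-v_j)\in(0,1]$. The parameter of the model is a point $p$ of the simplex
\[
\PP=\{(p_1,\dots,p_M)\in[0,1]^M : p_1+\dots+p_M=1\}.
\]
At time $0$, there is a bullet at each point of a Poisson point process of intensity $1$ on $\RR$. Independently, each bullet has \emph{type} $j$, that is speed $v_j$, with probability $p_j$. Two bullets that meet are both removed. Almost surely, no three bullets meet at once. A bullet is \emph{alive} at time $t$ if it has no collision in $[0,t]$, and it \emph{survives} if it is alive at all times.

We denote by $\rho_j(t)$ the intensity of the bullets of type $j$ alive at time $t$. It is non-increasing in $t$, and its limit $\rho_j(\infty)$ is the intensity of the survivors of type $j$.

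Two elementary properties are used throughout.

\paragraph{Locality:}
No bullet can enter the triangle $\{(x,s): 0\le s\le t,\ y-v_M(t-s)\leq x\leq y-v_1(t-s)\}$ from outside. The evolution in this triangle is therefore determined by the finitely many bullets of its base, so the model is well defined. In particular, whether a bullet started from $x$ is alive at time $t$ depends only on the initial condition in $[x-t,x+t]$.

\paragraph{Screening:}
Nothing crosses the trajectory of a living bullet. Choose finitely many bullets; their starting points cut the line into intervals. The chosen bullets are all alive at time $t$ if and only if, for each interval, the bullets of this interval, evolving on their own, do not touch the lines of the adjacent chosen bullets up to time $t$. In that case, they do evolve on their own up to time $t$.

\subsection{Dominant speeds}
For $x>0$, let $K_j(x)$ be the probability that the bullets started in $(0,x)$, evolving on their own, all annihilate without touching the two parallel lines of speed $v_j$ issued from $0$ and $x$. For $\lambda\in(0,\infty]$, set
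\begin{equation}\label{eq:kappa}
\kappa_j(\lambda)=p_j\int_0^\infty e^{-x/\lambda}K_j(x)\,\di x,
\qquad \kappa_j=\kappa_j(\infty).
\end{equation}
Lemma~\ref{lem:ring} below shows that $\kappa_j\leq 1$. We say that the type $j$ is \emph{dominant} if equality holds, and we write
\[
S(p)=\{j:\kappa_j=1\}.
\]
Note that $p_j>0$ for any $j\in S(p)$.

\section{Decay of the densities and phases}\label{sec:res}
\subsection{The exponents}
We write $f(t)\asymp g(t)$ if $f/g$ is bounded above and below on $[1,\infty)$ by positive constants, which may depend on the speeds and on $p$.

\begin{theorem}\label{thm:decay}
For any speeds $v_1<\dots<v_M$ and any $p\in\PP$, the set $S=S(p)$ is not empty. Let $d$ be its cardinality.
\begin{enumerate}
\item If $j\in S$, then $\rho_j(t)\asymp t^{-1+1/d}$.
\item If $j\notin S$, then $\rho_j(t)=O(1/t)$. If moreover $p_j>0$ and $\min S<j<\max S$, then $\rho_j(t)\asymp 1/t$.
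\end{enumerate}
In particular, the total density satisfies $\sum_j\rho_j(t)\asymp t^{-1+1/d}$.
\end{theorem}

So bullets survive if and only if $d=1$. Otherwise, up to constants, the total density lies between $t^{-1+1/M}$ and $t^{-1/2}$.

\subsection{The phase diagram}
The second theorem describes the dependence on $p$.

\begin{theorem}\label{thm:phases}
Fix any speeds $v_1<\dots<v_M$.
\begin{enumerate}
\item Each $\kappa_j$ is a continuous function of $p\in\PP$. Hence, for any set $A$ of types, $\{p:S(p)\subset A\}$ is open in $\PP$.
\item The density of survivors of type $j$ is continuous on $\PP$, and
\begin{equation}\label{eq:surv}
\rho_j(\infty)=\prod_{i\neq j}\frac{1-\kappa_i}{1+\kappa_i}.
\end{equation}
\item For any non-empty set $A$ of types, there is $p\in\PP$, with all its coordinates positive, such that $S(p)=A$. In particular, each of the exponents $0,\frac12,\frac23,\dots,\frac{M-1}{M}$ occurs.
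\end{enumerate}
\end{theorem}

\begin{remark}
The method does not locate the phase boundaries, and it does not say whether the parameter at which all the speeds coexist is unique. It gives the densities up to multiplicative constants, not their equivalents.
\end{remark}

\subsection{Applications to some examples}
\paragraph{Two speeds:}
Suppose that $p_1\geq p_2$. The bullets of an interval all annihilate when their types form a Dyck word, and the generating function of the Catalan numbers gives $\kappa_1=1$ and $\kappa_2=p_2/p_1$. We recover $\rho_1(\infty)=p_1-p_2$, and the exponent $1/2$ when $p_1=p_2$.

\paragraph{Three speeds:}
In the symmetric model, the regimes $q>1/4$, $q<1/4$ and $q=1/4$ of~\cite{HST21} correspond to $d=1$, $2$ and $3$. Our results show that symmetry plays no role in the exponents. For any three speeds, some weights make the three densities of order $t^{-2/3}$, and no weights give the total density an exponent other than $0$, $1/2$ or $2/3$.

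\paragraph{Four symmetric speeds:}
This is the model simulated in~\cite{KRL95}. Let $0<a<b$ and $q\in[0,1]$. Give the weight $q/2$ to each of the slow speeds $\pm a$, and the weight $(1-q)/2$ to each of the fast speeds $\pm b$.

\begin{corollary}\label{cor:four}
For any $0<a<b$, there is a non-empty compact set $I\subset(0,1)$ with the following property. If $q\in I$, then the four densities are of order $t^{-3/4}$. If $q\notin I$, then either the two slow densities or the two fast densities are of order $t^{-1/2}$, and the two others are $O(1/t)$.
\end{corollary}

\begin{proof}
By reflection, opposite speeds have the same $\kappa_j$. So $S$ is the slow pair, the fast pair, or the whole set. By Theorem~\ref{thm:phases}, the first two cases correspond to disjoint open subsets of $[0,1]$, which contain $1$ and $0$ respectively. Since $[0,1]$ is connected, the complement $I$ of their union is not empty. Theorem~\ref{thm:decay} gives the densities.
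\end{proof}

\section{Heuristic of the exponents}\label{sec:heu}
This section is only a guide to the proofs. At time $t$, living bullets travel in packs of parallel bullets, and the size of a pack of type $j$ is about
\[
Y_j(t)=\frac{1}{1-\kappa_j(t)}.
\]
Run the model on a ring with an odd number of bullets. Some bullet survives, and all the survivors have the same type. Written with generating functions, this remark says that
\[
Y_1(t)\,Y_2(t)\cdots Y_M(t)\asymp t.
\]

Suppose now that the packs of type $j$ are much smaller than the largest ones. For the type $j$ to win on a ring of circumference of order $t$, the large packs have to cancel almost exactly, which is unlikely. But the probability that $j$ wins is precisely the growth rate of $\log Y_j$ in the variable $\log t$. A type which is far behind therefore stops growing. In the end, $d$ of the $Y_j$ are comparable and the others are bounded, so the first ones are of order $t^{1/d}$. With about one pack in each interval of length $t$, the density is $t^{-1+1/d}$.

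\section{Proofs of Theorems~\ref{thm:decay} and~\ref{thm:phases}}\label{sec:proof}
Section~\ref{sec:ring} proves the product identity, and Section~\ref{sec:dens} compares $Y_j$ with $\rho_j$. The bound on cancellations is obtained in Section~\ref{sec:ribbon}, and it is turned into an estimate on the growth of $Y_j$ in Section~\ref{sec:growth}. The theorems follow in Sections~\ref{sec:p1} and~\ref{sec:p2}.

The letter $C$ denotes positive constants which depend only on the speeds, \emph{and not on $p$}. Their value may change from line to line.

\subsection{The model on a ring}\label{sec:ring}
\paragraph{Rings:}
A \emph{ring} of circumference $L$ is a finite configuration of bullets on $\RR/L\ZZ$, or equivalently an $L$-periodic configuration on $\RR$. For $0<\lambda<\infty$, let $\QQ_\lambda$ be the following law: $L$ is exponential with mean $\lambda$ and, given $L$, the bullets form a Poisson point process of intensity $1$ with i.i.d.\ types of law $p$. Almost surely, each collision involves two bullets, and different collisions occur at different times. We ignore the other rings.

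Two bullets of different types cannot both survive on a ring. So the survivors have a common type, and their number has the parity of the number of bullets. Set
\[
F_j(\lambda)=\QQ_\lambda(\text{a bullet of type $j$ survives}).
\]

\paragraph{Words:}
Choose a bullet of a ring and go once around the ring to the right, recording for each bullet its type and the gap to the next bullet. We get a \emph{word} $\omega=((j_1,g_1),\dots,(j_n,g_n))$, with $n\geq1$ letters and of length $L=g_1+\dots+g_n$. Conversely, a word defines a ring. Let $\WW_\lambda$ be the measure on words with density
\[
\prod_{i=1}^n p_{j_i}\,e^{-(1+1/\lambda)g_i}\,\di g_i .
\]
It is multiplicative under concatenation and invariant under cyclic shifts. The words with $n$ letters have total mass $z^n$, where $z=\lambda/(1+\lambda)$. Equivalently, under $\WW_\lambda$, the length has density $e^{-L/\lambda}\,\di L$, the first bullet is at $0$ and has a type of law $p$, and the other bullets are Poisson on $(0,L)$.

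For any measurable $\Psi\geq 0$ on words,
\begin{equation}\label{eq:root}
\QQ_\lambda\Big[\sum_{\text{bullets }b}\Psi(\text{word read from }b)\Big]
=\WW_\lambda\Big[\frac{L}{\lambda}\,\Psi\Big].
\end{equation}
Indeed, on both sides, the pair $(L,n)$ has weight $\lambda^{-1}e^{-(1+1/\lambda)L}L^n\,\di L/(n-1)!$ and, given this pair, the gaps are uniform on the simplex and the types are i.i.d.

\paragraph{Blocks:}
A \emph{$j$-block} is a word whose first bullet has type $j$ and is the only survivor of its ring. By screening, this means that the other bullets annihilate among themselves between the lines of speed $v_j$ issued from $0$ and $L$. Hence, the $j$-blocks have mass $\kappa_j(\lambda)$ under $\WW_\lambda$.

Finally, let $\sigma_j(x)$ be $p_j$ times the probability that the bullets started in $(0,x)$, evolving on their own, never touch the lines of speed $v_j$ issued from $0$ and $x$. By the Mecke formula, $\sigma_j(x)$ is the mean density of the survivors of type $j$ on a Poisson ring of circumference $x$.

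\begin{lemma}\label{lem:ring}
For $0<\lambda<\infty$, we have $\kappa_j(\lambda)<1$ and
\begin{equation}\label{eq:product}
\prod_{j=1}^M\frac{1+\kappa_j(\lambda)}{1-\kappa_j(\lambda)}=1+2\lambda .
\end{equation}
Moreover, $Y_j(\lambda)=1/(1-\kappa_j(\lambda))$ satisfies
\begin{equation}\label{eq:Y}
\lambda\,\frac{\di}{\di\lambda}\log Y_j(\lambda)=F_j(\lambda)
\qquad\text{and}\qquad
Y_j(\lambda)=1+\int_0^\infty e^{-x/\lambda}\sigma_j(x)\,\di x .
\end{equation}
\end{lemma}

\begin{proof}
Take a ring with exactly $i\geq1$ survivors, of type $j$, and read it from one of them. By screening, cutting the word at the survivors gives $i$ $j$-blocks. Conversely, in the ring of a concatenation of $i$ $j$-blocks, the survivors are exactly the first bullets of the blocks. Among the $n$ cyclic shifts of a word with $i$ survivors, $i$ start with a survivor. Therefore
\begin{equation}\label{eq:cycle}
\WW_\lambda\Big[\frac1n\,\ind{\text{exactly $i$ survivors, of type $j$}}\Big]=\frac{\kappa_j(\lambda)^i}{i}.
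\end{equation}
The number of survivors is odd if and only if $n$ is odd. Summing over $j$ and over odd $i$ gives
\[
\sum_{j=1}^M\ \sum_{i\text{ odd}}\frac{\kappa_j(\lambda)^i}{i}=\sum_{n\text{ odd}}\frac{z^n}{n}<\infty .
\]
So $\kappa_j(\lambda)<1$ and $\sum_j\artanh\kappa_j(\lambda)=\artanh z$, which is~\eqref{eq:product}.

Summing~\eqref{eq:cycle} over all $i$ gives $\log Y_j(\lambda)=\WW_\lambda[n^{-1}\ind{\text{type $j$ survives}}]$. The operator $\lambda\frac{\di}{\di\lambda}$ multiplies the integrand by $L/\lambda$, and~\eqref{eq:root} gives the first part of~\eqref{eq:Y}. For the second part, the words whose first bullet is a survivor of type $j$ have mass $\sum_{i\geq1}\kappa_j(\lambda)^i$, and also mass $\int_0^\infty e^{-x/\lambda}\sigma_j(x)\,\di x$.
\end{proof}

Since $0\leq F_j\leq1$, the function $Y_j\geq1$ is non-decreasing and $Y_j(\lambda)/\lambda$ is non-increasing. We also have
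\begin{equation}\label{eq:basic}
2^{-M}(1+2\lambda)\leq\prod_{j=1}^M Y_j(\lambda)\leq1+2\lambda
\qquad\text{and}\qquad
\sum_{j=1}^M F_j(\lambda)\geq\frac{\lambda}{1+2\lambda},
\end{equation}
the last quantity being the probability that the number of bullets is odd.

\subsection{From the ring to the line}\label{sec:dens}
\begin{lemma}\label{lem:dens}
For any type $j$ and any $t,\lambda\in(0,\infty)$:
\begin{enumerate}
\item $\rho_j(t)\leq C\,Y_j(t)/t$;
\item with probability at least $t\rho_j(t)/(C\,Y_j(t))$, some bullet of type $j$ started in $[0,t]$ is alive at time $t$;
\item $Y_j(\lambda)\leq1+\int_0^\infty e^{-x/\lambda}\rho_j(x/2)\,\di x$;
\item $\rho_j(\infty)=\lim_{\lambda\to\infty}Y_j(\lambda)/\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
We can assume that $p_j>0$. Add two bullets of type $j$ at points $x<x'$ with $x'-x\leq\delta t$. By screening, they are both alive at time $t$ if and only if three independent events occur, which concern the bullets on the left of $x$, those on the right of $x'$, and those in between. The product of the first two probabilities is $\rho_j(t)/p_j$. The line of any bullet of another type started in $(x,x')$ leaves the strip between the two added bullets before time $t$. So the third event says that the sides of this strip are never touched, and its probability is $\sigma_j(x'-x)/p_j$.

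Let $X$ be the number of bullets of type $j$ started in $[0,\delta t]$ and alive at time $t$. Then $\EE[X]=\delta t\rho_j(t)$ and, by the Mecke formula and~\eqref{eq:Y},
\[
\EE[X^2]=\EE[X]+2\rho_j(t)\int_0^{\delta t}(\delta t-y)\,\sigma_j(y)\,\di y
\leq 2e\,Y_j(t)\,\EE[X].
\]
The inequalities $\EE[X]^2\leq\mathbb{P}(X>0)\,\EE[X^2]\leq\EE[X^2]$ give points 1 and 2.

By locality, on a Poisson ring of circumference $x$, the bullets of type $j$ alive at time $x/2$ have density $\rho_j(x/2)$. So $\sigma_j(x)\leq\rho_j(x/2)$, which gives point 3.

Point 3 implies that $\lim Y_j(\lambda)/\lambda\leq\rho_j(\infty)$. For the converse, suppose that $\rho_j(\infty)>0$, and let $X$ count the survivors of type $j$ started in $[0,x]$. The computation of the second moment holds with $t=\infty$, and $\EE[X]^2\leq\EE[X^2]$ reads
\[
\rho_j(\infty)\,x^2\leq x+2\int_0^x(x-y)\,\sigma_j(y)\,\di y .
\]
Integrating against $e^{-x/\lambda}\,\di x$, we get $2\rho_j(\infty)\lambda^3\leq\lambda^2+2\lambda^2(Y_j(\lambda)-1)$. Hence $\rho_j(\infty)\leq Y_j(\lambda)/\lambda$.
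\end{proof}

\subsection{Large packs rarely cancel}\label{sec:ribbon}
The next lemma is the central step of the proof.

\begin{lemma}\label{lem:ribbon}
Let $D$ be a non-empty set of types and let $0<t\leq\lambda<\infty$. On a ring, let $B$ be the number of bullets alive at time $t$ whose type is not in $D$. Let $E$ be the event that some bullet with a type in $D$ is alive at time $t$, but that no such bullet survives. Then
\[
\QQ_\lambda\Big[\frac{\ind{E}}{1+B}\Big]\leq\frac{C}{\min_{k\in D}Y_k(t)} .
\]
\end{lemma}

\begin{proof}
We replace the last bullet of $D$ to die by a ribbon of parallel bullets, and then count the ways of undoing this operation.

\smallskip
\emph{Short blocks.}
Call a $k$-block \emph{short} if its length is at most $\delta t$, and \emph{long} otherwise. All the collisions of a short block occur before time $t$. Let $\kappa'_k$ be the mass of the short $k$-blocks under $\WW_\lambda$. Since $\kappa_k\leq1$,
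\[
1-\kappa_k(t)\geq p_k\int_0^\infty(1-e^{-x/t})K_k(x)\,\di x\geq(e^\delta-1)\,\WW_t(\text{long $k$-blocks}).
\]
As $\lambda\geq t$, we have $\kappa_k'\geq\kappa_k(t)-\WW_t(\text{long $k$-blocks})$, and so
\begin{equation}\label{eq:short}
1-\kappa'_k\leq\frac{1+1/\delta}{Y_k(t)} .
\end{equation}

\smallskip
\emph{The pivot.}
On $E$, let $\tau>t$ be the time of the last collision which involves a bullet with a type in $D$. We call this bullet the \emph{pivot}; if both bullets of the collision qualify, we take the one of smaller type. The other bullet is its \emph{partner}. For $k\in D$, let $\mathcal{A}_k$ be the set of words whose ring is in $E$ and whose first bullet is the pivot and has type $k$. By~\eqref{eq:root},
\begin{equation}\label{eq:ak}
\QQ_\lambda\Big[\frac{\ind{E}}{1+B}\Big]=\sum_{k\in D}a_k,
\qquad\text{where } a_k=\WW_\lambda\Big[\frac{L}{\lambda}\,\frac{\ind{\mathcal{A}_k}}{1+B}\Big].
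\end{equation}

\smallskip
\emph{Insertion.}
Fix $k\in D$. Take $\omega\in\mathcal{A}_k$ and short $k$-blocks $\beta_1,\dots,\beta_i$, with $i\geq0$, and form the word
\begin{equation}\label{eq:fact}
\omega'=\omega\,\beta_1\cdots\beta_i .
\end{equation}
In the ring of $\omega'$, the first bullets of these $i+1$ factors are parallel; we call them the \emph{ribbon}. By screening, the other bullets of the blocks die before time $t$ without touching the ribbon. The other bullets of $\omega$ evolve as in the ring of $\omega$ until time $\tau$, when the partner hits the ribbon. This has three consequences for the ring of $\omega'$.
\begin{itemize}
\item[(a)] We have $B(\omega')=B(\omega)$.
\item[(b)] All the bullets of type $k$ outside the ribbon die strictly before $\tau$, because the partner does not have type $k$. No bullet of the ribbon dies before $\tau$.
\item[(c)] Just before $\tau$, the living bullets outside the ribbon are the partner and at most $B$ others. So the number $m$ of bullets of the ribbon that eventually die satisfies $1\leq m\leq1+B$.
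\end{itemize}

\smallskip
\emph{Undoing the insertion.}
Suppose that we know the ring of $\omega'$, without a marked bullet, and the integer $m$. By~(b), the ribbon consists of the survivors of type $k$ and of the $m$ bullets of type $k$ that die last. It cuts the ring into the factors of~\eqref{eq:fact}, and $\omega$ is the factor containing the first bullet that hits the ribbon. So the ring and $m$ determine both the first bullet of $\omega'$ and the factorisation.

Let $N(\omega')$ be the number of factorisations of a word $\omega'$ of the form~\eqref{eq:fact}. By~(a) and~(c), the sum of $N$ over the words read from the different bullets of a ring is at most $1+B$. Using the multiplicativity of $\WW_\lambda$, the inequality $L(\omega)\leq L(\omega')$, and then~\eqref{eq:root}, we obtain
\[
a_k\sum_{i\geq0}(\kappa'_k)^i\leq\WW_\lambda\Big[\frac{L}{\lambda}\,\frac{N}{1+B}\Big]\leq1 .
\]
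So $a_k\leq1-\kappa'_k$, and we conclude by~\eqref{eq:short} and~\eqref{eq:ak}.
\end{proof}

We deduce that, if a type often wins at some scale, then a type with much smaller packs seldom wins at somewhat larger scales.

\begin{lemma}\label{lem:two}
For any types $j,k$ and any $0<t\leq\lambda<\infty$,
\[
F_k(t)\,F_j(\lambda)\leq C\left(\frac t\lambda+\Big(\frac\lambda t\Big)^{1/2}\Big(\frac{Y_j(t)}{Y_k(t)}\Big)^{1/(2M)}\right).
\]
\end{lemma}

\begin{proof}
Write $F=F_k(t)$, which we can suppose positive, and set $\theta=tF/6$. The monotonicity properties of the $Y_i$ give
\begin{equation}\label{eq:ratio}
\frac{Y_j(\theta)}{Y_k(\theta)}\leq\frac6F\,\frac{Y_j(t)}{Y_k(t)} .
\end{equation}
If $Y_j(\theta)\geq Y_k(\theta)$, then $(Y_j(t)/Y_k(t))^{1/(2M)}\geq F/6$, and the lemma holds. Otherwise, order the values $Y_i(\theta)$, and cut the list at the largest ratio of consecutive values between $Y_j(\theta)$ and $Y_k(\theta)$. The types above the cut form a set $D$ such that $k\in D$, $j\notin D$ and, by~\eqref{eq:ratio},
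\begin{equation}\label{eq:gap}
\frac{\max_{i\notin D}Y_i(\theta)}{\min_{i\in D}Y_i(\theta)}
\leq\Big(\frac{Y_j(\theta)}{Y_k(\theta)}\Big)^{1/M}
\leq\frac6F\Big(\frac{Y_j(t)}{Y_k(t)}\Big)^{1/M}.
\end{equation}

Let $q$ be the probability that, on the line, some bullet of type $k$ started in $[0,\theta]$ is alive at time $\theta$. This event depends only on $[-\theta,2\theta]$, so it has the same probability for an arc of length $\theta$ on a ring of circumference $L\geq3\theta$. Such a ring is covered by at most $2L/\theta$ arcs of length $\theta$. Under $\QQ_t$, a union bound gives
\[
F\leq\frac{3\theta}{t}+\frac{2t}{\theta}\,q=\frac F2+\frac{12\,q}{F},
\qquad\text{so that}\qquad q\geq\frac{F^2}{24}.
\]

We now work under $\QQ_\lambda$. Let $G$ be the event that $L\geq3\theta$ and that some bullet of type $k$ is alive at time $\theta$. The ring contains $\lfloor L/(3\theta)\rfloor$ disjoint arcs of length $3\theta$, which give independent trials, and this number takes each value with probability at most $3\theta/\lambda$. Hence
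\begin{equation}\label{eq:Gc}
\QQ_\lambda(G^c)\leq\frac{3\theta}{\lambda}\sum_{n\geq0}(1-q)^n\leq\frac{12\,t}{\lambda F}.
\end{equation}
Define $E$ and $B$ as in Lemma~\ref{lem:ribbon}, at time $\theta$. By locality and Lemma~\ref{lem:dens},
\[
\QQ_\lambda[(1+B)\ind{G}]\leq1+\lambda\sum_{i\notin D}\rho_i(\theta)\leq C\,\frac\lambda\theta\,\max_{i\notin D}Y_i(\theta).
\]
The Cauchy--Schwarz inequality, Lemma~\ref{lem:ribbon} and~\eqref{eq:gap} then give
\begin{equation}\label{eq:EG}
\QQ_\lambda(E\cap G)^2\leq\QQ_\lambda\Big[\frac{\ind{E}}{1+B}\Big]\,\QQ_\lambda[(1+B)\ind{G}]
\leq\frac{C}{F^2}\,\frac\lambda t\,\Big(\frac{Y_j(t)}{Y_k(t)}\Big)^{1/M}.
\end{equation}
If the type $j$ survives, then no type of $D$ does. So $F_j(\lambda)\leq\QQ_\lambda(G^c)+\QQ_\lambda(E\cap G)$, and the lemma follows from~\eqref{eq:Gc} and~\eqref{eq:EG}.
\end{proof}

\subsection{A type that falls behind stops growing}\label{sec:growth}
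Set $Y(t)=\max_jY_j(t)$ and $\varepsilon=1/(4M)$.

\begin{proposition}\label{prop:trap}
For any $p\in\PP$, any type $j$ and any $t\geq1$,
\[
0\leq Y_j(t)^{-\varepsilon}-(1-\kappa_j)^{\varepsilon}\leq C\,Y(t)^{-\varepsilon}.
\]
\end{proposition}

\begin{proof}
For $u\geq0$, let $h_j(u)=\log Y_j(e^u)$ and $h(u)=\max_jh_j(u)$. By~\eqref{eq:Y} and~\eqref{eq:basic}, the $h_j$ are continuously differentiable and
\[
0\leq h_j'\leq1,\qquad\sum_jh_j'\geq\frac13,\qquad0\leq h_j(0)\leq\log3 .
\]
Lemma~\ref{lem:two} becomes, for $u,r\geq0$,
\begin{equation}\label{eq:star}
h_k'(u)\,h_j'(u+r)\leq C\Big(e^{-r}+e^{r/2-(h_k(u)-h_j(u))/(2M)}\Big).
\end{equation}
Only these properties are used below. The difficulty is that~\eqref{eq:star} says nothing when $h_k'$ is small, so we first show that the types which are growing are close to the maximum.

Let $\gamma=1/(3M^2)$, and say that $j$ is \emph{active} at $u$ if $h_j'(u)\geq\gamma$. At each point, some type is active. Moreover:
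\begin{itemize}
\item[$(\ast)$] For any $0\leq u\leq u'$, there are points $s\leq s'$ of $[u,u']$ and a type $a$, active at $s$ and at $s'$, such that $h_a(s')-h_a(s)\geq\gamma(u'-u)$.
\end{itemize}
Indeed, the $M$ closed sets $\{h_a'\geq1/(3M)\}\cap[u,u']$ cover $[u,u']$. One of them is non-empty and has measure at least $(u'-u)/M$, and we take its extreme points.

\smallskip
\emph{Step 1: there are constants $r_0,b>0$ such that, if $k$ is active at $u$ and $j$ is active at $u'\geq u+r_0$, then $h_j(u')\geq h_k(u)-Mb$.}

Choose $r_0>0$ with $Ce^{-r_0}\leq\gamma^2/2$, where $C$ is the constant of~\eqref{eq:star}. If $u'-u\in[r_0,2r_0]$, then~\eqref{eq:star} bounds $h_k(u)-h_j(u)$ by a constant $b$, and so $h_j(u')\geq h_k(u)-b$.

In general, take $u=u_0<\dots<u_N=u'$ with steps in $[r_0,2r_0]$, and types $a_n$ active at $u_n$, with $a_0=k$ and $a_N=j$. The numbers $x_n=h_{a_n}(u_n)$ satisfy $x_{n+1}\geq x_n-b$. They also satisfy $x_n\geq x_m$ if $n\geq m$ and $a_n=a_m$. So their running minimum can decrease only when a type appears for the first time, and then by at most $b$. Hence $x_N\geq x_0-Mb$.

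\smallskip
\emph{Step 2: if $j$ is active at $u$, then $h_j(u)\geq h(u)-C$.}

This is clear if $u\leq2r_0$. Otherwise, fix a type $k$. Let $u_0$ be the last point of $[0,u-2r_0]$ at which $k$ is active, with $u_0=0$ if there is none. Then
\[
h_k(u)\leq h_k(u_0)+\gamma(u-2r_0-u_0)+2r_0 .
\]
Apply $(\ast)$ to the interval $[u_0+r_0,u-r_0]$ to get $a$, $s$ and $s'$. We have $h_a(s)\geq h_k(u_0)-C$: this is Step~1 if $k$ is active at $u_0$, and otherwise it follows from $h_k(0)\leq\log3$. Using Step~1 between $s'$ and $u$,
\[
h_j(u)\geq h_a(s')-Mb\geq h_k(u_0)+\gamma(u-2r_0-u_0)-C\geq h_k(u)-C .
\]

\smallskip
\emph{Step 3: for $u\leq u'$, we have $h(u')\geq h(u)+\gamma(u'-u)-C$.}

Take $a$, $s$ and $s'$ as in $(\ast)$. Then $h(u')\geq h_a(s)+\gamma(u'-u)$, and $h_a(s)\geq h(u)-C$ by Step~2.

\smallskip
\emph{Step 4: for any $j$ and $u$, we have $h_j'(u)\leq Ce^{-\varepsilon(h(u)-h_j(u))}$.}

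Let $r=\varepsilon(h(u)-h_j(u))$. If $r>u$, then $r\leq\varepsilon(r+\log3)$, so $r$ is bounded and the claim is trivial. Otherwise, let $k$ be active at $u-r$. By Step~2,
\[
h_k(u-r)-h_j(u-r)\geq h(u)-r-C-h_j(u)=(4M-1)\,r-C .
\]
Since $\frac12-\frac{4M-1}{2M}\leq-1$, inequality~\eqref{eq:star} at the point $u-r$ gives $\gamma\,h_j'(u)\leq Ce^{-r}$.

\smallskip
\emph{Conclusion.}
By Step~4, $0\leq-(e^{-\varepsilon h_j})'\leq Ce^{-\varepsilon h}$. By Step~3, the integral of $e^{-\varepsilon h}$ over $[u,\infty)$ is at most $Ce^{-\varepsilon h(u)}$. As $e^{-h_j}$ tends to $1-\kappa_j$, integrating from $u=\log t$ to infinity proves the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:decay}}\label{sec:p1}
In this section, the constants $c_1,c_2,\dots$ are positive and may depend on $p$.

\paragraph{The sizes of the packs:}
By definition, $Y_j$ is unbounded if and only if $j\in S$. So $S$ is not empty, by~\eqref{eq:basic}. For $j\in S$, Proposition~\ref{prop:trap} gives $Y_j(t)\geq Y(t)/C$ for all $t\geq1$. The product in~\eqref{eq:basic} is therefore of order $Y(t)^d$, and
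\[
Y_j(t)\asymp t^{1/d}\ \text{ if }j\in S,\qquad Y_j(t)\asymp1\ \text{ if }j\notin S .
\]
Point 1 of Lemma~\ref{lem:dens} now gives all the upper bounds of the theorem.

\paragraph{Lower bound for a dominant type:}
Let $j\in S$. We have $\rho_j(s)\leq c_1s^{-1+1/d}$ for all $s>0$, and $\rho_j$ is non-increasing. Split the integral in point 3 of Lemma~\ref{lem:dens} at $x=2t$. For $\lambda\geq t\geq1$, this gives
\[
c_2\lambda^{1/d}\leq Y_j(\lambda)\leq c_3t^{1/d}+\lambda\,\rho_j(t).
\]
Take $\lambda=Rt$, with $R\geq1$ such that $c_2R^{1/d}\geq c_3+1$. Then $\rho_j(t)\geq t^{-1+1/d}/R$.

\paragraph{Lower bound for an intermediate type:}
Let $\min S<j<\max S$ with $p_j>0$, and let $t\geq1$. Let $H$ be the event that $L\geq6t$ and that the ring contains, at time $t$, a living bullet of type $\min S$ and a living bullet of type $\max S$. By the previous bounds and point 2 of Lemma~\ref{lem:dens}, applied in two disjoint arcs of length $3t$, we have $\QQ_t(H)\geq c_4$.

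Subtract $v_j$ from all the speeds, and see the ring as a periodic configuration. Call a bullet started from $x$ a \emph{cut} if, up to time $t$, the bullets started in $(-\infty,x]$ stay in $(-\infty,x]$ and the other ones stay in $(x,\infty)$.

We claim that, on $H$, there is a cut. Among the bullets alive at time $t$, there are two consecutive ones such that the left one has a non-positive speed and the right one has a positive speed. Label them $0$ and $m+1$, and let $x_0<x_1<\dots<x_{m+1}$ be the starting points of the bullets from the first to the second. Let $n\in\{0,\dots,m\}$ be the largest index such that the bullets $0,\dots,n$ stay in $(-\infty,x_n]$ up to time $t$; the index $0$ has this property. Suppose that a bullet $i\in\{n+1,\dots,m\}$ reaches $x_n$, at a time $s\leq t$. Its speed is negative. Any bullet strictly between $n$ and $i$ stays on the left of the bullet $i$ until it dies or until time $s$. If it reaches time $s$, then it is on the left of its own starting point, so its speed is negative too. Hence the bullets $0,\dots,i$ stay in $(-\infty,x_i]$, which contradicts the choice of $n$. As the bullets $0$ and $m+1$ screen the rest of the line, the bullet $n$ is a cut.

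Now take a word with $L\geq6t$ whose first bullet is a cut, and replace its first letter $(a,g)$ by the two letters $(a,g'),(j,g)$, where $g'>0$ is arbitrary. This opens the ring along the cut, and the new bullet of type $j$ is alive at time $t$. The operation is injective and increases $L$. After integration over $g'$, it multiplies the measure $\WW_t$ by $p_jt/(1+t)\geq p_j/2$. Using~\eqref{eq:root} before and after the operation, and then locality,
\[
\frac{p_j}{2}\,\QQ_t(H)\leq\QQ_t\big[\#\{\text{bullets of type $j$ alive at time $t$}\}\,\ind{L\geq6t}\big]\leq t\,\rho_j(t).
\]
So $\rho_j(t)\geq c_5/t$. This completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:phases}}\label{sec:p2}
\paragraph{Continuity:}
For finite $t$, the $j$-blocks with $n$ letters contribute to $\kappa_j(t)$ a polynomial in $p$, bounded by $(t/(1+t))^n$. So $\kappa_j(t)$ is continuous on $\PP$. By~\eqref{eq:basic}, $Y(t)\geq t^{1/M}/2$. Proposition~\ref{prop:trap} then shows that $(1-\kappa_j(t))^\varepsilon$ converges to $(1-\kappa_j)^\varepsilon$ uniformly on $\PP$. Hence $\kappa_j$ is continuous, and the set
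\[
\{p:S(p)\subset A\}=\{p:\kappa_i<1\text{ for all }i\notin A\}
\]
is open.

\paragraph{Density of the survivors:}
By~\eqref{eq:product},
\[
\frac{Y_j(\lambda)}{\lambda}=\frac{1+2\lambda}{\lambda\,(1+\kappa_j(\lambda))}\ \prod_{i\neq j}\frac{1-\kappa_i(\lambda)}{1+\kappa_i(\lambda)} .
\]
The left-hand side tends to $\rho_j(\infty)$, by Lemma~\ref{lem:dens}. If $\kappa_j=1$, the first factor on the right tends to $1$. If $\kappa_j<1$, then $\kappa_i=1$ for some $i\neq j$, and the product tends to $0$. In both cases, we get~\eqref{eq:surv}, and the continuity of $\rho_j(\infty)$ follows.

\paragraph{Existence of all the phases:}
We use the lemma of Knaster, Kuratowski and Mazurkiewicz~\cite{KKM29}. It concerns a simplex whose vertices are indexed by a finite set $A$, and closed subsets $(Z_j)_{j\in A}$ of this simplex. If, for each non-empty $A'\subset A$, the face spanned by $A'$ is contained in $\bigcup_{j\in A'}Z_j$, then $\bigcap_{j\in A}Z_j$ is not empty.

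Let $A$ be a non-empty set of types. The open set $\{p:S(p)\subset A\}$ contains the compact face $\{p:p_i=0\text{ for all }i\notin A\}$ of $\PP$. For $\eta>0$ small enough, it therefore contains the simplex
\[
\Sigma=\{p\in\PP:p_i=\eta\text{ for all }i\notin A\},
\]
whose vertices are indexed by $A$. The sets $Z_j=\{p\in\Sigma:\kappa_j=1\}$, for $j\in A$, are closed. If $p$ is in the face of $\Sigma$ spanned by $A'$, then $p_j=0$ for $j\in A\setminus A'$, so $S(p)$ is a non-empty subset of $A'$. The lemma gives a point $p\in\Sigma$ such that $S(p)=A$. Its coordinates outside $A$ are equal to $\eta$, and those in $A$ are positive because the corresponding types are dominant. \qed

\end{document}
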